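# Tribes are asymptotically optimal: the sharp constant in the Kahn–Kalai–Linial theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every balanced Boolean function of $n$ variables has a variable of influence at least $(1-o(1))\frac{\ln n}{n}$. This matches the tribes function of Ben-Or and Linial and closes the factor 2 gap left by the theorem of Kahn, Kalai and Linial. We determine the optimal constant for every mean and, for increasing functions, for every fixed bias. In particular, we obtain the constant $4/\ln^2 2$ predicted by Falik and Samorodnitsky, and the sharp differential form of the Friedgut–Kalai threshold theorem.

## 1. Introduction

Give $\{0,1\}^n$ the product measure $\mu_p$, and put $q=1-p$. For a real function $g$, let
$$D_jg=g|_{x_j=1}-g|_{x_j=0},\qquad \mathrm{Inf}_j(g)=\mathbb E|D_jg|,\qquad I(g)=\sum_j\mathrm{Inf}_j(g).$$
Boolean functions take values in $\{0,1\}$.

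### Previous results

Let $p=1/2$. Ben-Or and Linial [2] constructed the *tribes* function, which is asymptotically balanced and has all influences $(1+o(1))\frac{\ln n}{n}$. Kahn, Kalai and Linial [9] proved that this order is optimal. To my knowledge, the best constants known are
$$\sum_j\mathrm{Inf}_j(f)^2\ge(4-o(1))\,\mathrm{Var}(f)^2\,\frac{\ln^2n}{n},\qquad \max_j\mathrm{Inf}_j(f)\ge(2-o(1))\,\mathrm{Var}(f)\,\frac{\ln n}{n};\tag{1.1}$$
see [9, 5, 13]. For balanced $f$ this gives $\frac12\cdot\frac{\ln n}{n}$, half the value for tribes.

Falik and Samorodnitsky [5] derived (1.1) from
$$\sum_j\mathrm{Inf}_j(f)^2\ge4\,\mathrm{Var}(f)\exp\Big(-\frac12\cdot\frac{I(f)}{\mathrm{Var}(f)}\Big).\tag{1.2}$$
They conjectured that $\frac12$ can be replaced by $\frac{\ln2}2$. They noted that the optimal constant in the first inequality of (1.1) would then be $4/\ln^22$.

For general $p$, Rossignol [13] improved the bounds of Talagrand [14] and Friedgut–Kalai [6]. He proved the second inequality of (1.1) with $\frac{q-p}{pq\ln(q/p)}$ in place of $2$, and asked for the optimal threshold bound at $p=1/2$.

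### New results

Define
$$\alpha=\frac1{p\ln(1/p)},\qquad\beta=\frac1{q\ln(1/q)},\qquad J_p(m)=\min\Big\{\alpha(1-m)\ln\frac1{1-m},\ \beta m\ln\frac1m\Big\}.$$
Then $J_{1/2}(1/2)=1$ and $J_{1/2}(m)\ge\frac2{\ln2}m(1-m)$. Call a function *admissible* if it is increasing or if $p=1/2$. Thus every function on the uniform cube is admissible.

**Theorem 1.** *For all $p_0,\varepsilon>0$ there is $L_0$ with the following property. Let $p\in[p_0,1-p_0]$, and let $f$ be a nonconstant admissible Boolean function such that*
$$L(f):=\ln\frac{\mathrm{Var}(f)}{\sum_j\mathrm{Inf}_j(f)^2}\ge L_0 .$$
*Then $I(f)\ge(1-\varepsilon)\,J_p(\mathbb Ef)\,L(f)$.*

**Theorem 2 (sharp KKL theorem).** *Uniformly over $p\in[p_0,1-p_0]$ and admissible Boolean functions $f$ of $n$ variables,*
$$\max_j\mathrm{Inf}_j(f)\ \ge\ \Big(\frac1n\sum_j\mathrm{Inf}_j(f)^2\Big)^{1/2}\ \ge\ (1-o(1))\,J_p(\mathbb Ef)\,\frac{\ln n}n .$$
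*For all $p,m\in(0,1)$, asymptotic equality holds throughout for some increasing $f_n$ with $\mathbb Ef_n\to m$. On the uniform cube,*
$$\min_{\mathbb Ef=1/2}\ \max_j\mathrm{Inf}_j(f)=(1+o(1))\frac{\ln n}n .$$

Theorem 2 gives the predicted constant $4/\ln^22$ in (1.1). Theorem 1 gives (1.2) with $\frac{\ln2}2+\varepsilon$ in the exponent and a constant $c_\varepsilon>0$ in place of $4$. This is the Falik–Samorodnitsky conjecture in asymptotic form. We do not prove its exact form.

**Corollary 3 (sharp thresholds).** *Let $A_n\subset\{0,1\}^n$ be nontrivial, increasing and invariant under a transitive group of coordinate permutations. Uniformly for $p\in[p_0,1-p_0]$,*
$$\frac{d}{dp}\mu_p(A_n)\ge(1-o(1))\,J_p(\mu_p(A_n))\ln n,$$
*and $J_p(m)$ cannot be increased at any $p,m\in(0,1)$. Define $p_n(m)$ by $\mu_{p_n(m)}(A_n)=m$. If $p_n(1/2)\to p\in(0,1)$ and $0<m_1<m_2<1$, then*
$$p_n(m_2)-p_n(m_1)\le\frac{1+o(1)}{\ln n}\int_{m_1}^{m_2}\frac{dm}{J_p(m)} .$$
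*This bound is attained whenever the same branch of $J_p$ is minimal throughout $[m_1,m_2]$.*

### Method

Vu and Tran [15] proved the Courtade–Kumar conjecture by comparing the production of a concave entropy with influences. They prove an inequality on one edge that is exact for the extremizer, and average it by convexity. They keep the contribution of selected coordinates, and control the rest through quadratic energy and hypercontractive estimates.

We follow this scheme with tribes in place of the dictator. The entropy becomes $J_p$, and the edge becomes a block of coordinates (Section 3). The new difficulty is that an arbitrary function does not come with blocks. We show that, after smoothing and a random restriction, the coordinates can be partitioned into blocks that behave like tribes (Sections 4 and 5).

Other ideas are borrowed as follows. Section 3 is a functional isoperimetric inequality in the spirit of Bobkov [4]. Random restrictions were used to prove the KKL theorem in [10]. Conditioning to obtain nearly product measures is a standard device; see [1].

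## 2. Preliminaries

Throughout, $p\in[p_0,1-p_0]$, $J=J_p$, and $C$ denotes constants depending only on $p_0$. Norms of vectors are Euclidean. Put
$$\Gamma(g)=\sum_j(D_jg)^2,\qquad\mathcal E(g)=\mathbb E\,\Gamma(g),\qquad \mathrm{Ent}(h)=\mathbb Eh\ln h-\mathbb Eh\ln\mathbb Eh .$$
For a set $K$ of coordinates, a *$K$-fibre* of $g$ is the function of $x_K$ obtained by fixing all other coordinates. The symbols $\mathbb E_K,I_K,\mathcal E_K,\mathrm{Ent}_K$ denote quantities computed on $K$-fibres, so they are functions of the coordinates outside $K$. Fibres of admissible functions are admissible.

We use the standard Poincaré and logarithmic Sobolev inequalities (see [7, 13]):
$$\mathbb E|h-\mathbb Eh|\le I(h),\qquad\mathrm{Var}(h)\le\mathcal E(h),\qquad\mathrm{Ent}(h^2)\le C\,\mathcal E(h).\tag{2.1}$$
Let $T_s$ be a random set containing each coordinate independently with probability $s$. Expectations involving $T_s$ average over it as well. For any set function $G$, Russo's formula reads
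$$\frac d{ds}\mathbb EG(T_s)=\sum_i\mathbb E\big[G(T_s\cup i)-G(T_s\setminus i)\big]=\frac1s\,\mathbb E\sum_{i\in T_s}\big[G(T_s)-G(T_s\setminus i)\big].\tag{2.2}$$

*Duality* means replacing $f(x)$ by $1-f(\mathbf 1-x)$ and $p$ by $q$. It preserves influences and admissibility, and $J_q(1-m)=J_p(m)$.

The first lemma is the classical edge-isoperimetric inequality; see [8].

**Lemma 4.** *If $f$ is Boolean and admissible with mean $m$, then $I(f)\ge\alpha m\ln\frac1m$ and $I(f)\ge\beta(1-m)\ln\frac1{1-m}$.*

*Proof.* By duality it suffices to prove the first bound. Let $m_0,m_1$ be the means of the two sections in one coordinate. By admissibility we may assume $m_0\le m_1$. Induction on the dimension reduces the claim to $\alpha\,\mathrm{Ent}(x\mapsto m_x)\le m_1-m_0$. By homogeneity take $m_1=1$. The left side is convex in $m_0$, and equality holds at $m_0=0$ and $m_0=1$. ∎

Put $B=2/p_0$ and, for $0<\gamma\le1$, put $\gamma_*=\gamma/(1+B\gamma)$. Part (a) below is a hypercontractive inequality for erasures (compare [12]), proved by Gross's differentiation argument [7]. Part (b) with $\gamma=1$ is a case of the noise sensitivity theorem of [3].

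**Lemma 5.** *Let $0<\theta,\gamma\le1$, and let $h,g$ take values in $[0,1]$.*

*(a) We have $\mathbb E(\mathbb E_{T_\theta}h)^{1+\gamma}\le(\mathbb Eh)^{1+\theta\gamma_*}$.*

*(b) Suppose $I(g)\le AvL$ and $\sum_j\mathrm{Inf}_j(g)^2\le ve^{-L}$, where $A,L\ge1$ and $v>0$. Then*
$$\sum_j\mathbb E\big(\mathbb E_{T_\theta}|D_jg|\big)^{1+\gamma}\le AvL\,e^{-\gamma_*\theta L},\tag{2.3}$$
$$\mathbb E(\mathbb E_{T_\theta}g)^{1+\gamma}-(\mathbb Eg)^{1+\gamma}\le\frac{Av}{\gamma_*}\,e^{-\gamma_*\theta L}.\tag{2.4}$$

*Proof.* (a) Let $F(s,\gamma)=\mathbb E(\mathbb E_{T_s}h)^{1+\gamma}$. On a $T$-fibre with $H=\mathbb E_Th>0$, put $Z_i=\mathbb E_{T\setminus i}h/H$ for $i\in T$. This is a function of $x_i$ with mean $1$, bounded by $1/p_0$. Superadditivity of relative entropy with respect to a product measure, and $h\le1$, give
$$\sum_{i\in T}\mathbb EZ_i\ln Z_i\le\mathrm{Ent}_T(h)/H\le\ln(1/H).$$
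By convexity, $(1+\gamma)p_0^{-\gamma}\le1+B\gamma$. Comparing the second derivatives of $z^{1+\gamma}$ and $z\ln z$ on $(0,1/p_0]$ therefore gives
$$\mathbb EZ_i^{1+\gamma}-1\le\gamma(1+B\gamma)\,\mathbb EZ_i\ln Z_i .$$
By (2.2), it follows that $s\,\partial_sF\ge\gamma(1+B\gamma)\,\partial_\gamma F$.

Define $\gamma(s)$ on $[\theta,1]$ by $\gamma(s)^{-1}+B=(s/\theta)(\gamma^{-1}+B)$. Then $s\gamma'(s)=-\gamma(s)(1+B\gamma(s))$, so $F(s,\gamma(s))$ is nondecreasing. Since $\gamma(1)\ge\theta\gamma_*$, part (a) follows.

(b) Hölder's inequality gives $\sum_j\mathrm{Inf}_j(g)^{1+t}\le AvLe^{-tL}$ for $t\in[0,1]$. With (a), this proves (2.3).

Next, $\mathbb E_{T\setminus j}g=\mathbb E_{T\cup j}g+(x_j-p)\,\mathbb E_TD_jg$. Whenever $y,y+z\ge0$,
$$(y+z)^{1+\gamma}\le y^{1+\gamma}+(1+\gamma)y^\gamma z+|z|^{1+\gamma}.$$
So (2.2) bounds $-\frac d{ds}\mathbb E(\mathbb E_{T_s}g)^{1+\gamma}$ by the left side of (2.3) at density $s$. Integrate over $s\in[\theta,1]$. ∎

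## 3. An entropy inequality for blocks

The function $J$ is concave, and $0\le J(m)\le\min\{\alpha m,\beta(1-m)\}$. Hence it is $C$-Lipschitz. Put $\omega(z)=\alpha z_++\beta(-z)_+$.

**Lemma 6.** *If $J$ is differentiable at $m\in(0,1)$, then for every $y\in[0,1]$,*
$$J(m)+J'(m)(y-m)-J(y)\le\omega(y-m).$$

*Proof.* The left side is convex in $y$ and vanishes at $y=m$. So it suffices to check $y=0$ and $y=1$. By duality, assume that the first branch of $J$ is minimal at $m$. With $t=\ln\frac1{1-m}$ we have $J(m)=\alpha(1-m)t$ and $J'(m)=\alpha(1-t)$.

At $y=1$ both sides equal $\alpha(1-m)$. At $y=0$ the left side is $\alpha(t-m)$. This is at most $\alpha tm$, because $(1-m)t\le m$. Minimality of the first branch gives $\alpha t\le\beta\,\frac{m\ln(1/m)}{1-m}\le\beta$. ∎

We next smooth the corner of $J$. Fix $\eta\in(0,1)$ and put
$$\Phi(m)=\int_0^1J\big((1-\eta)m+\eta v\big)\,dv .$$
Then $|\Phi-J|\le C\eta$, the function $\Phi$ is concave and $C$-Lipschitz, and $\Phi'$ is $(C/\eta)$-Lipschitz. For small $\tau=\tau(\eta,p_0)>0$, define
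$$\chi(z)=(1+\eta)\,\omega(z)\,\frac{|z|}{|z|+\tau}.$$
This function is convex, and $\chi(z)\le\min\{(1+\eta)\omega(z),\,C_\eta z^2\}$. Moreover,
$$\Phi(m)+\Phi'(m)(y-m)-\Phi(y)\le\chi(y-m)\qquad(m,y\in[0,1]).\tag{3.1}$$
Indeed, write $z=y-m$. The left side is at most $\omega(z)$, by averaging Lemma 6, and it is also at most $Cz^2/\eta$. If $|z|\ge\tau/\eta$, then $\chi(z)\ge\omega(z)$. Otherwise $\chi(z)\ge\eta z^2/\tau$, which suffices when $\tau$ is small.

For $g$ with values in $[0,1]$, define
$$\mathrm{Osc}(g)=\min_{m\in[0,1]}\mathbb E\chi(g-m),$$
and let $\mathrm{Osc}_K(g)$ be this quantity on $K$-fibres.

**Lemma 7.** *For every partition $\mathcal K$ of the coordinates and every $\theta\in(0,1]$,*
$$\mathbb E\Phi(\mathbb E_{T_\theta}g)-\mathbb E\Phi(g)\le\sum_{K\in\mathcal K}\mathbb E\min\big\{\mathrm{Osc}_K(g),\ C_\eta\,\theta\,\mathcal E_K(g)\big\}.$$

*Proof.* List the blocks as $K_1,K_2,\dots$. Let $\mathcal F_k$ be generated by the first $k$ blocks, and put $M_k=\mathbb E[g\mid\mathcal F_k]$. Let $m_k$ be a minimizer in $\mathrm{Osc}_{K_k}(g)$. It does not depend on $x_{K_k}$, so $\bar m_k=\mathbb E[m_k\mid\mathcal F_k]$ is $\mathcal F_{k-1}$-measurable. Concavity, the martingale property, (3.1) and Jensen's inequality give
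$$\begin{aligned}\mathbb E\Phi(M_{k-1})-\mathbb E\Phi(M_k)&\le\mathbb E\big[\Phi(\bar m_k)+\Phi'(\bar m_k)(M_k-\bar m_k)-\Phi(M_k)\big]\\&\le\mathbb E\chi(M_k-\bar m_k)\le\mathbb E\chi(g-m_k).\end{aligned}$$
Summing gives $\Phi(\mathbb Eg)-\mathbb E\Phi(g)\le\sum_K\mathbb E\,\mathrm{Osc}_K(g)$.

Apply this on each $T$-fibre, with blocks $K\cap T$. The quantity $\mathbb E_K\mathrm{Osc}_{K\cap T}(g)$ is at most $\mathrm{Osc}_K(g)$, since we may use one constant on the whole $K$-fibre. By (2.1) it is also at most $C_\eta\sum_{j\in K\cap T}\mathbb E_K(D_jg)^2$. Average over $T=T_\theta$. ∎

**Lemma 8.** *Fix $\eta$. For admissible $\psi$ with values in $[0,1]$, uniformly as $I(\psi)\to0$,*
$$\mathrm{Osc}(\psi)\le(1+\eta+o(1))\,\frac{I(\psi)}{\ln(1/I(\psi))}.$$

*Proof.* Assume $\psi$ is nonconstant. Put $\Lambda=\ln(1/I(\psi))$, $\kappa=\Lambda^{-3}$ and $m=\mathbb E\psi$. By (2.1), $\Pr(|\psi-m|\ge\kappa)\le\Lambda^3e^{-\Lambda}$.

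We have $I(\psi)=\int I(1_{\{\psi>y\}})\,dy$. Apply the first bound of Lemma 4 for $y>m+\kappa$, and the second for $y<m-\kappa$. This gives
$$I(\psi)\ge(\Lambda-3\ln\Lambda)\,\mathbb E\,\omega_\kappa(\psi-m),\qquad\omega_\kappa(z):=\alpha(z-\kappa)_++\beta(-z-\kappa)_+ .$$
Treating $|z|>\Lambda^{-2}$ and $|z|\le\Lambda^{-2}$ separately, we find
$$\chi(z)\le\frac{1+\eta}{1-1/\Lambda}\,\omega_\kappa(z)+C_\eta\Lambda^{-2}|z| .$$
Take expectations and use $\mathbb E|\psi-m|\le I(\psi)$. ∎

It remains to find a partition in which almost all the energy lies in fibres of total influence at most $e^{-(1-o(1))L}$.

## 4. Regularization

Let $g$ take values in $[0,1]$, and ignore coordinates on which it does not depend. Put
$$h_j=D_jg,\qquad a_j=\mathbb E|h_j|,\qquad w_j=\mathbb Eh_j^2\le a_j .$$
Let $\nu_j$ be the probability measure with density $h_j^2/w_j$ with respect to $\mu_p$. Write $\bar x=x-p\mathbf 1$. Let $d(b)$ be the relative entropy of $\mathrm{Bernoulli}(p+b)$ with respect to $\mathrm{Bernoulli}(p)$, so that $2b^2\le d(b)\le Cb^2$. Define
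$$b_j=(b_{ji})_i=\mathbb E_{\nu_j}\bar x,\qquad\ell_j=\mathrm{KL}(\nu_j\,\|\,\mu_p),\qquad\lambda_j=\sum_id(b_{ji}).$$
Then $\ell_j-\lambda_j\ge0$ is the relative entropy of $\nu_j$ with respect to the product of its marginals.

From now on we consider sequences and suppress their index. The dimension and $p\in[p_0,1-p_0]$ may vary along a sequence.

**Definition.** A sequence $(g,L)$, with $g$ admissible and $L\to\infty$, is *regular* if:

- **(R1)** $I(g)=O(L)$ and $\mathbb E\,\Gamma(g)^3=O(L^3)$;
- **(R2)** $\sum_jw_j\ell_j=O(L^2)$ and $\sum_jw_j(\ell_j-\lambda_j)=o(L^2)$;
- **(R3)** $\sum_{j:\,a_j>e^{-L}}a_j=o(L)$, and $\sum_ja_j^2\le e^{-cL}$ for some constant $c>0$.

**Proposition 9.** *Let $f$ be a sequence of admissible Boolean functions with $\sum_j\mathrm{Inf}_j(f)^2\le e^{-L}$ and $I(f)\le AL$, where $L\to\infty$ and $A\ge1$ is fixed. For each $\zeta\in(0,1)$ there is a regular sequence $(g,L')$ with $\mathbb Eg=\mathbb Ef+o(1)$ and*
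$$\frac{I(g)}{L'}+\mathbb EJ(g)\le\frac{I(f)}L+CA\zeta+o(1).$$

*Proof.* Implied constants may depend on $A$ and $\zeta$.

*Smoothing.* Let $\tilde f(x)=\mathbb Ef(Y)$, where $Y$ is obtained from $x$ by resampling each coordinate independently with probability $\zeta/L$. This preserves the mean and admissibility, and it increases no influence. By (2.1) on fibres,
$$\mathbb EJ(\tilde f)\le C\,\mathbb E|\tilde f-f|\le CA\zeta .$$
Given $x$, the $Y_j$ are independent with variances at least $pq\zeta/L$, and $|D_j\tilde f(x)|\le|\mathbb ED_jf(Y)|$. Bessel's inequality gives $\sum_j\mathrm{Var}(Y_j)(\mathbb ED_jf(Y))^2\le1$. Hence
$$\Gamma(\tilde f)=O(L)\quad\text{pointwise}.\tag{4.1}$$
In the $p$-biased Fourier basis,
$$\sum_{i,j}\mathbb E(D_iD_j\tilde f)^2=(pq)^{-2}\sum_S|S|(|S|-1)(1-\zeta/L)^{2|S|}\hat f(S)^2=O(L^2).\tag{4.2}$$

*Choosing the density.* Put $\Theta(s)=\sum_j\mathbb E\,\mathrm{Ent}_{T_s}\big((D_j\tilde f)^2\big)$. By (2.1) and (4.2), $0\le\Theta(s)=O(sL^2)$.

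Let $g$ be a random $T$-fibre of $\tilde f$, where $T=T_\theta$ and the other coordinates are drawn from $\mu_p$. For $j\in T$,
$$w_j\ell_j=\mathrm{Ent}_T\big((D_j\tilde f)^2\big),\qquad w_j\lambda_j=\sum_{i\in T}\mathrm{Ent}_{\{i\}}\big(\mathbb E_{T\setminus i}(D_j\tilde f)^2\big).$$
Neither right side depends on whether $j\in T$. The chain rule says that
$$\mathbb E\,\mathrm{Ent}_{\{i\}}(\mathbb E_{T\setminus i}h)=\mathbb E\,\mathrm{Ent}_T(h)-\mathbb E\,\mathrm{Ent}_{T\setminus i}(h)\qquad(i\in T).$$
Together with (2.2), it gives
$$\mathbb E\sum_{j\in T}w_j\ell_j=\theta\,\Theta(\theta),\qquad\mathbb E\sum_{j\in T}w_j(\ell_j-\lambda_j)=\theta^2\Big(\frac{\Theta(\theta)}\theta-\Theta'(\theta)\Big).\tag{4.3}$$
With $s_0=L^{-1/2}$,
$$\int_{s_0}^1\Big(\frac{\Theta(s)}s-\Theta'(s)\Big)\frac{ds}s=\frac{\Theta(s_0)}{s_0}-\Theta(1)=O(L^2).$$
So we can fix $\theta\in[s_0,1]$ for which the bracket in (4.3) is $O(L^2/\ln L)$. Put
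$$\gamma=1/\ln L,\qquad L'=\theta L/(1+2B\gamma).$$
Then $L'\sim\theta L\ge\sqrt L$, and the two expectations in (4.3) are $O(L'^2)$ and $o(L'^2)$.

*The other conditions.* The expectation of $I(g)$ is at most $\theta I(f)$. For fixed $x$, $\Gamma(g)$ is a sum of independent $[0,1]$-valued variables, with total mean $O(L')$ by (4.1). Its third moment is therefore $O(L'^3)$. By (2.3),
$$\mathbb E\sum_{j\in T:\,a_j>e^{-L'}}a_j\le e^{\gamma L'}\,\mathbb E\sum_{j\in T}a_j^{1+\gamma}\le A\theta L\,e^{\gamma L'-\gamma_*\theta L}=o(L'),$$
because $\gamma_*\theta L-\gamma L'\sim B\gamma^2\theta L\to\infty$.

Now use Lemma 5(b) with exponent $1$ in place of $\gamma$. It gives $\mathbb E\sum_{j\in T}a_j^2\le A\theta Le^{-\theta L/(1+B)}$. It also shows that the variance of the mean of $g$ tends to $0$.

*Choosing the fibre.* By Markov's inequality, with probability at least $\zeta/2$ the quantity $I(g)/L'+\mathbb EJ(g)$ is at most $1+\zeta$ times its expectation. Each $O(\cdot)$ condition fails with probability at most $\zeta/20$ if its constant is large enough. The remaining conditions, with $c=1/(2+2B)$, and $\mathbb Eg=\mathbb Ef+o(1)$ can be met with probability $1-o(1)$. Hence some fibre satisfies all of them. ∎

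## 5. Finding the tribes

**Proposition 10.** *Let $(g,L)$ be regular and let $\varepsilon>0$. For all sufficiently late terms of the sequence, there is a partition $\mathcal K$ of the coordinates with*
$$\sum_{K\in\mathcal K}\mathbb E\Big[\mathcal E_K(g)\,1\big\{I_K(g)>e^{-(1-\varepsilon)L}\big\}\Big]\le\varepsilon L .$$

For tribes, $b_j$ is essentially a multiple of the indicator of the tribe containing $j$. We will find the blocks by clustering the vectors $b_j$.

*Proof.* It suffices to prove the statement for small $\varepsilon$, with threshold $e^{-(1-4\varepsilon)L}$ and right side $O(\varepsilon)L$, where the implied constant does not depend on $\varepsilon$. Write $\Gamma=\Gamma(g)$ and $\mathcal E=\sum_jw_j=O(L)$. We may assume $\mathcal E\ge\varepsilon L$, since otherwise any partition works.

Put $\pi_j=w_j/\mathcal E$ and $r_j=(1+\ell_j-\lambda_j)^{1/2}$. We write $O_P$ and $o_P$ for bounds in probability along the sequence. For $j\sim\pi$, regularity gives
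$$a_j/w_j=O_P(1),\qquad\|b_j\|^2=O_P(L),\qquad r_j=o_P(\sqrt L),\qquad\lambda_j\ge L-o_P(L).\tag{5.1}$$
The first three follow from Markov's inequality and $2\|b_j\|^2\le\ell_j$. For the last, Jensen's inequality gives $\ell_j\ge\ln(w_j/a_j^2)$, as in [5], and (R3) gives $\pi(a_j>e^{-L})\to0$.

**Step 1: concentration.** For every vector $v$,
$$\mathbb E_{\nu_j}|\langle\bar x-b_j,v\rangle|\le r_j\|v\|.\tag{5.2}$$
This is the usual entropy argument for concentration (compare [11]). Put $Z=\langle\bar x-b_j,v\rangle$. Under the product of the marginals of $\nu_j$, Hoeffding's lemma gives $\mathbb Ee^{t|Z|}\le2e^{t^2\|v\|^2/8}$. The variational formula for relative entropy then yields
$$t\,\mathbb E_{\nu_j}|Z|\le\ell_j-\lambda_j+\ln2+t^2\|v\|^2/8 .$$
Optimize over $t>0$.

**Step 2: coordinates biased under $\nu_j$ are influential under $\nu_j$.** Put $e_{ji}=\mathbb E_{\nu_j}|h_i|$. We claim that for every set $F$ of coordinates,
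$$\|b_j1_F\|\le2r_j+C\,\frac{a_j}{w_j}\Big(\sum_{i\in F}e_{ji}^2\Big)^{1/2}.\tag{5.3}$$
Let $t=w_j/(2a_j)$ and $\varphi=(h_j^2-t^2)_+$. Write $\varphi=\xi h_j^2$ with $0\le\xi\le1$. Since $\varphi\ge h_j^2-t|h_j|$, we have $\mathbb E_{\nu_j}\xi\ge1/2$. Put $b'=\mathbb E_{\nu_j}[\xi\bar x]$. By (5.2), $\|b'-(\mathbb E_{\nu_j}\xi)\,b_j\|\le r_j$. Hence
$$\|b_j1_F\|\le2r_j+2\|b'1_F\| .$$

Now $b'_i=pq\,\mathbb ED_i\varphi/w_j$, which vanishes for $i=j$. For $i\ne j$, fix all coordinates except $i$ and $j$. On the resulting square, $h_j$ depends only on $x_i$, and $h_i$ depends only on $x_j$. So $U=\max|h_j|$ and $U'=\max|h_i|$ are attained at a common corner. Also $|D_ih_j|=|D_jh_i|\le2U'$.

If $U\le t$, then $D_i\varphi=0$. Otherwise
$$|D_i\varphi|\le|D_i(h_j^2)|\le4UU'\le4U^2U'/t .$$
Each corner has conditional probability at least $p_0^2$, so $\mathbb E|D_i\varphi|\le(C/t)\,\mathbb E[h_j^2|h_i|]$. Thus $|b_i'|\le Ce_{ji}/t$, which proves (5.3).

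**Step 3: a Markov chain on the coordinates.** Let $Q(j,i)=d(b_{ji})/\lambda_j$, with $Q(j,j)=1$ if $\lambda_j=0$. Let $j_0,j_1,\dots$ be the Markov chain with kernel $Q$ and $j_0\sim\pi$. When $\lambda_j>0$ we have $Q(j,F)\le C\|b_j1_F\|^2/\lambda_j$. So (5.1) and (5.3) show that, for any sequence of sets $\mathcal P$ of pairs,
$$\sum_{(j,i)\in\mathcal P}w_je_{ji}^2=o(L^2)\quad\Longrightarrow\quad\Pr\big((j_0,j_1)\in\mathcal P\big)\to0.\tag{5.4}$$
Also, if functions $0\le\xi_i\le1$ satisfy $\sum_i\pi_i\mathbb E_{\nu_i}\xi_i\to0$, then Cauchy–Schwarz and (R1) give
$$\mathbb E\Big[\Gamma\sum_ih_i^2\xi_i\Big]\le(\mathbb E\Gamma^3)^{1/2}\Big(\mathbb E\sum_ih_i^2\xi_i\Big)^{1/2}=o(L^2).\tag{5.5}$$
We deduce three facts.

**(a)** *If $\pi(F)\to0$, then $\Pr(j_k\in F)\to0$ for each fixed $k$.*

By (5.5),
$$\sum_j\sum_{i\in F}w_je_{ji}^2\le\mathbb E\Big[\Gamma\sum_{i\in F}h_i^2\Big]=o(L^2).$$
So (5.4) gives the case $k=1$. In other words, $Q(j,F)=o_P(1)$ under $\pi$. By induction the same holds under the law of $j_{k-1}$, which proves (a).

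Consequently (5.1) holds for each fixed $j_k$. Likewise, any set of pairs with vanishing probability for $(j_0,j_1)$ has vanishing probability for $(j_k,j_{k+1})$.

**(b)** *For any deterministic vectors $v_i$ with $\|v_i\|\le\sqrt L$, and each fixed $k$, we have $\langle b_{j_k}-b_{j_{k+1}},v_{j_{k+1}}\rangle=o_P(L)$.*

By (a) we may take $k=0$. Fix $\sigma>0$, and put
$$\mathcal P=\{(j,i):|\langle b_j-b_i,v_i\rangle|>2\sigma L\},\qquad E_{ji}=\{x:|\langle\bar x-b_j,v_i\rangle|>\sigma L\}.$$
By (5.2), $\nu_j(E_{ji})\le\rho_j:=\min\{1,r_j/(\sigma\sqrt L)\}$. By (5.1), $\sum_j\pi_j\rho_j\to0$.

If $(j,i)\in\mathcal P$, then $E_{ii}\cup E_{ji}$ is the whole cube. Cauchy–Schwarz on each of the two sets gives
$$w_je_{ji}^2\le2\,\mathbb E[h_j^2h_i^21_{E_{ii}}]+2\rho_j\,\mathbb E[h_j^2h_i^2].$$
Each term sums to $o(L^2)$, by (5.5) with $\xi_i=1_{E_{ii}}$ and with $\xi_j=\rho_j$ respectively. Now (5.4) proves (b).

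**(c)** *If $\|v_j\|=O_P(\sqrt L)$ under $\pi$, then for fixed $k\le m$,*
$$\langle b_{j_k}-b_{j_m},v_{j_m}\rangle=o_P(L).\tag{5.6}$$

By (a), truncation and scaling, we may assume $\|v_i\|\le\sqrt L$ for all $i$. Since (b) holds for every sequence of families $(v_i)$, it holds uniformly over such families. It therefore also holds for random families independent of the chain.

Let $k\le l<m$. The triple $(j_l,j_{l+1},j_m)$ has the law of $(j_l,j_{l+1},\phi(j_{l+1}))$, where $\phi$ is an independent random map with $\phi(i)\sim Q^{m-l-1}(i,\cdot)$. Applying (b) to the family $(v_{\phi(i)})_i$ gives $\langle b_{j_l}-b_{j_{l+1}},v_{j_m}\rangle=o_P(L)$. Sum over $l$.

**Step 4: the chain reaches a cluster.** Apply (5.6) to consecutive steps, with $v_i=b_i$, and telescope. For each fixed $m$,
$$\|b_{j_m}\|^2+\sum_{k<m}\|b_{j_k}-b_{j_{k+1}}\|^2=\|b_{j_0}\|^2+o_P(L).\tag{5.7}$$
Choose a constant $A$ with $\pi(\|b_j\|^2>(A-1)L)\le\varepsilon$. Put $A'=\sqrt A/(\varepsilon p_0^2)$, and choose $\delta\in(0,1)$ so small that
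$$(1-\varepsilon)(1-\delta)^2-3\delta A'\ge1-2\varepsilon.\tag{5.8}$$
Let $S_i=\{k:\|b_k-b_i\|\le\delta\sqrt L\}$. Call $i$ a *centre* if
$$\|b_i\|^2\le AL,\qquad\lambda_i\ge(1-\delta)L,\qquad Q(i,S_i)\ge1-\delta .$$
We claim that for a large constant $M$, one of $j_0,\dots,j_{M-1}$ is a centre with probability at least $1-2\varepsilon-o(1)$.

Call step $k$ *long* if $j_{k+1}\notin S_{j_k}$. By (5.7) and (a), with probability at least $1-\varepsilon-o(1)$ both of the following hold:

- all of $j_0,\dots,j_{M-1}$ satisfy the first two conditions for a centre;
- at most $A/\delta^2$ of the first $M$ steps are long.

If in addition none of these coordinates is a centre, then each step had conditional probability more than $\delta$ of being long. The number of long steps minus the sum of their conditional probabilities is a martingale with variance at most $M$. By Chebyshev's inequality, this case has probability at most $M/(\delta M-A/\delta^2)^2$. That is at most $\varepsilon$ for large $M$, which proves the claim.

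**Step 5: the blocks.** Choose a maximal family $\mathcal C$ of centres whose sets $S_c$ are pairwise disjoint. By maximality, each centre $i$ has some $c(i)\in\mathcal C$ with $\|b_i-b_{c(i)}\|\le2\delta\sqrt L$.

For $c\in\mathcal C$, the $k$th marginal of $\nu_c$ has density $y_{ck}=1+b_{ck}(x_k-p)/(pq)$. Put
$$Z_c(x)=\sum_{k\in S_c}\ln\big(\varepsilon+(1-\varepsilon)y_{ck}\big).$$
Then $\mathbb Ee^{Z_c}=1$. On the cube, $Z_c$ is affine, and its gradient $t_c$ satisfies $\|t_c\|\le\|b_c\|/(\varepsilon pq)\le A'\sqrt L$. Concavity of the logarithm gives
$$\mathbb E_{\nu_c}Z_c\ge(1-\varepsilon)\sum_{k\in S_c}d(b_{ck})\ge(1-\varepsilon)(1-\delta)^2L .$$
For every $j$ we have $\mathbb E_{\nu_j}Z_c=\mathbb E_{\nu_c}Z_c+\langle b_j-b_c,t_c\rangle$.

Say that $c$ *covers* $j$ if $\mathbb E_{\nu_j}Z_c\ge(1-2\varepsilon)L$. By (5.8), this holds whenever $\langle b_j-b_c,t_c\rangle\ge-3\delta A'L$. In particular, $c$ covers every $j\in S_c$.

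Apply (5.6) with $v_i=t_{c(i)}$ for centres and $v_i=0$ otherwise. Outside an event of probability $o(1)$, whenever $j_m$ is a centre with $m<M$, the centre $c=c(j_m)$ satisfies
$$\langle b_{j_0}-b_c,t_c\rangle=\langle b_{j_0}-b_{j_m},t_c\rangle+\langle b_{j_m}-b_c,t_c\rangle\ge-3\delta A'L .$$
By Step 4, the covered coordinates therefore have $\pi$-measure at least $1-2\varepsilon-o(1)$.

For each $c\in\mathcal C$, form a block $K_c$ containing $S_c$. Add every other covered coordinate to the block of one centre that covers it. Make the uncovered coordinates singleton blocks.

**Step 6: the estimate.** The event $R_c=\{Z_c\ge(1-3\varepsilon)L\}$ depends only on $x_{K_c}$, and $\mu_p(R_c)\le e^{-(1-3\varepsilon)L}$. For $j\in K_c$, (5.2) gives
$$1-\nu_j(R_c)\le\frac{A'r_j}{\varepsilon\sqrt L}.$$
Give the pair $(j,x)$ the energy $h_j(x)^2\mu_p(x)$. Call it *good* if $\Gamma(x)\le L^2$ and, for some $c$, we have $j\in K_c$ and $x\in R_c$. We have $\mathbb E[\Gamma1_{\{\Gamma>L^2\}}]\le L^{-4}\,\mathbb E\Gamma^3=o(1)$. So, by Step 5 and (5.1), the pairs that are not good have total energy at most $2\varepsilon\mathcal E+o(L)$.

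On any $K_c$-fibre, good pairs contribute at most $L^2\mu_p(R_c)\le L^2e^{-(1-3\varepsilon)L}$ to $\mathcal E_{K_c}(g)$. If the fibre has $I_{K_c}(g)>e^{-(1-4\varepsilon)L}$, this contribution is at most $L^2e^{-\varepsilon L}I_{K_c}(g)$. Since $\sum_K\mathbb EI_K(g)=I(g)=O(L)$, the good pairs in all such fibres have total energy $o(1)$.

The fibres above the threshold thus have total energy at most $2\varepsilon\mathcal E+o(L)=O(\varepsilon)L$. ∎

## 6. Proofs of the main results

**Proposition 11.** *Every regular sequence satisfies $J(\mathbb Eg)\le\mathbb EJ(g)+I(g)/L+o(1)$.*

*Proof.* Fix $\eta,\varepsilon\in(0,1)$ and $u>0$, and put $\theta=u/L$. By (R1), (R3) and (2.4) with $\gamma=1$,
$$\mathbb E|\mathbb E_{T_\theta}g-\mathbb Eg|=O(e^{-c'u}).$$
Here $c'>0$ and the implied constant do not depend on $\eta,\varepsilon,u$.

Apply Lemma 7 to the partition from Proposition 10. On fibres with $I_K(g)\le e^{-(1-\varepsilon)L}$, use Lemma 8. On the other fibres, use the energy term. This gives
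$$\Phi(\mathbb Eg)-\mathbb E\Phi(g)\le O(e^{-c'u})+\frac{1+\eta+o(1)}{1-\varepsilon}\cdot\frac{I(g)}L+C_\eta u\varepsilon .$$
Recall that $|\Phi-J|\le C\eta$ and $I(g)=O(L)$. Take the upper limit along the sequence. Then let $\varepsilon\to0$, $u\to\infty$ and $\eta\to0$, in that order. ∎

### Proof of Theorem 1

Suppose the theorem fails. Then there is a sequence with $L=L(f)\to\infty$ and
$$I(f)<(1-\varepsilon)J(m)L,\qquad m=\mathbb Ef.\tag{6.1}$$
Pass to a subsequence along which $m$ converges.

*Case 1: the limit lies in $(0,1)$.* Here $I(f)=O(L)$ and $\sum_j\mathrm{Inf}_j(f)^2\le e^{-L}$. For every $\zeta\in(0,1)$, Propositions 9 and 11 give
$$J(m)\le I(f)/L+C\zeta+o(1).$$
Since $J(m)$ is bounded away from $0$, this contradicts (6.1) for small $\zeta$.

*Case 2: the limit is $0$ or $1$.* By duality assume $m\to0$. Then (6.1) gives $I(f)<(1-\varepsilon)\alpha mL$, and we have $\sum_j\mathrm{Inf}_j(f)^2\le me^{-L}$.

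Fix $u>0$ and $\gamma\in(0,1]$, and put $H=\mathbb E_{T_{u/L}}f$. Apply Lemma 4 on fibres, then Jensen's inequality for the density $H/m$, then (2.4) with $v=m$:
$$\frac uL\,I(f)\ \ge\ \alpha\,\mathbb EH\ln\frac1H\ \ge\ -\frac{\alpha m}\gamma\ln\frac{\mathbb EH^{1+\gamma}}m\ \ge\ -\frac{\alpha m}\gamma\ln\Big(m^\gamma+\frac C{\gamma_*}e^{-\gamma_*u}\Big).$$
Hence
$$\liminf\frac{I(f)}{\alpha mL}\ge\frac{\gamma_*}\gamma-\frac{\ln(C/\gamma_*)}{\gamma u}.$$
Let $u\to\infty$ and then $\gamma\to0$. The right side tends to $1$, a contradiction. ∎

### Proof of Theorem 2

*Lower bound.* Assume $f$ is nonconstant, and put $W=\sum_j\mathrm{Inf}_j(f)^2$. We may suppose $W\le J(\mathbb Ef)^2\ln^2n/n$. Since $J(\mathbb Ef)\le C\,\mathrm{Var}(f)$, this gives $L(f)\ge(1-o(1))\ln n$. Theorem 1 and $\sqrt{W/n}\ge I(f)/n$ finish the proof.

*Sharpness.* We adjust the tribes construction so that it works for every $n$. Fix $p,m\in(0,1)$. Put
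$$k=\lceil\ln n/\ln(1/p)\rceil,\qquad s=\lfloor n/k\rfloor,$$
and define $r$ by $(1-r)^s=1-m$. Thus $r\sim\frac kn\ln\frac1{1-m}$.

Let $w$ be the largest integer with $p^w\ge r$. Then $k-w\to\infty$. Start with the subcube $\{x_1=\dots=x_w=1\}$ of $\{0,1\}^k$, and delete minimal points one at a time. Each point has mass $o(r)$, so we reach an increasing set with measure in $[r,(1+o(1))r]$.

An increasing set of measure $r'$ has all influences at most $r'/p$. So the OR of $s$ copies of our set, on disjoint variables, has mean $m+o(1)$ and all influences at most
$$(1+o(1))\,\frac rp\,(1-m)=(1+o(1))\,\alpha(1-m)\ln\frac1{1-m}\cdot\frac{\ln n}n .$$
Duality gives the other branch of $J_p$.

For $p=m=1/2$ we can achieve exact balance. The mean is at least $1/2$. Continue deleting minimal points from individual copies. Each deletion lowers the mean by at most $2^{-k}\le1/n$, so we can bring it within $1/n$ of $1/2$, and the displayed bound still holds. Changing the function on a set of measure at most $1/n$ now balances it. This changes each influence by at most $2/n$. ∎

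### Proof of Corollary 3

By transitivity, all influences of $1_{A_n}$ are equal. By Russo's formula, their sum is $\frac d{dp}\mu_p(A_n)$. So Theorem 2 gives the differential inequality. That inequality implies $p_n(m_1),p_n(m_2)\to p$, and integrating it gives the bound on the width.

For sharpness, take $s=\lceil p^{-w}\rceil$ disjoint tribes of size $w$, and let $A_n$ be the event that some tribe consists entirely of ones. This event is invariant under a transitive group, and $\ln n\sim w\ln(1/p)$. At bias $p+t/(\alpha\ln n)$, its measure tends to $m(t)=1-\exp(-e^t)$, and the derivative in $t$ converges as well. Since
$$m'(t)=(1-m(t))\ln\frac1{1-m(t)},$$
both bounds are attained on the first branch of $J_p$. The dual construction attains the second. ∎
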